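\documentclass[final]{siamltex}
\usepackage{amsmath,amsfonts,amssymb}

\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Theorem}{Theorem}
\newtheorem{Proposition}[Lemma]{Proposition}
\newtheorem{Corollary}[Lemma]{Corollary}
\newtheorem{Remark}[Lemma]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\TT}{\mathrm T}
\newcommand{\eps}{\varepsilon}
\newcommand{\cH}{\mathcal H}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cO}{\mathcal O}
\newcommand{\cX}{\mathcal X}
\newcommand{\cE}{\mathcal E}

\begin{document}

\title{Convergence to traveling waves in gradient reaction-diffusion
systems: a dichotomy}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the gradient structure of a reaction-diffusion system forces
invasion fronts to converge to traveling waves exactly when all
diffusivities are equal. In that case every bounded solution in an infinite
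cylinder which has steep initial data and outruns the linear spreading speed
approaches a set of variational traveling waves. Under non-degeneracy
assumptions it converges exponentially to a single wave. If two
diffusivities differ, by however little, then for a suitable polynomial
potential the velocity of a front obeys, with any given accuracy, any given
autonomous differential equation of any order. Two components suffice. In
particular, there are stable oscillating fronts, chaotic fronts, and open
sets of initial data whose fronts have no asymptotic speed.
\end{abstract}

\numberwithin{equation}{section}

\section{Introduction}

A central prediction of the theory of reaction-diffusion equations is that
one phase invades another through a front of fixed shape and constant speed.
The model case is the scalar equation $u_t=u_{zz}-V'(u)$, where $V$ has two
wells of different depths. Kanel' \cite{kanel} proved convergence to a
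traveling wave for such equations, and Fife and McLeod \cite{fm} obtained
an exponential rate for general front-like data. Results of this kind in
cylinders are due to Roquejoffre \cite{roq}. Muratov and Novaga \cite{mn}
proved exponential convergence for a broad class of scalar equations in
cylinders and singled out the gradient structure as its cause. Their proof
also uses the comparison principle, so it leaves open how much the gradient
structure accomplishes by itself.

The natural setting for this question is the system
\begin{equation}\label{pde}
u_t=D\Delta u-\nabla_uV(u,y),\qquad D=\mathrm{diag}(d_1,\dots,d_m),\quad d_j>0,
\end{equation}
for $u(y,z,t)\in\R^m$, with $(y,z)\in\Sigma=\Omega\times\R$. Here
$\Omega\subset\R^{n-1}$ is a smooth bounded domain, and the case $\Sigma=\R$
is included. On each connected component of $\partial\Sigma$ we impose
\begin{equation}\label{bc}
\text{either}\quad u=0\quad\text{or}\quad\partial_\nu u=0.
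\end{equation}
Formally, \eqref{pde} is the $L^2$ gradient flow of
$\int(\frac12\sum_jd_j|\nabla u_j|^2+V)$. A linear change of $u$ brings to
this form every relaxational Ginzburg-Landau model with constant, symmetric,
positive definite mobility and stiffness matrices. For $m\geq2$ there is in
general no comparison principle. A traveling wave is a solution
$\bar u(y,z-ct)$, so that its profile satisfies \eqref{bc} and
\begin{equation}\label{trav}
D\Delta\bar u+c\bar u_z-\nabla_uV(\bar u,y)=0.
\end{equation}

The variational theory of fronts for \eqref{pde} assumes equal
diffusivities. In cylinders it was developed by Muratov \cite{m04} and by
Lucia, Muratov and Novaga \cite{lmn}, who constructed traveling waves by
minimization. On the line, global convergence was proved by Risler
\cite{risler} and by Oliver-Bonafoux and Risler \cite{obr}. To our knowledge,
two questions have remained open. Do invasion fronts of gradient systems in
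cylinders always approach traveling waves? And is the equality of the
diffusivities only a limitation of the method? We show that the answer to
the first question is yes when the diffusivities are equal, and that for
every other $D$ the motion of a front can be essentially arbitrary.

The results are stated and compared with earlier work in
Sec.~\ref{s:main}. Sec.~\ref{s:prel} contains the hypotheses and some
auxiliary facts. Equal diffusivities are treated in Sec.~\ref{s:equal}. In
Sec.~\ref{s:local} we construct fronts with many slow degrees of freedom for
unequal diffusivities, and in Sec.~\ref{s:proof} we complete the proofs.

\paragraph{Some notation}
For $c>0$ we write $\|u\|_c^2=\int_\Sigma e^{cz}|u|^2$, and denote by
$L^2_c$, $H^1_c$, $H^2_c$ the corresponding Lebesgue and Sobolev spaces on
$\Sigma$. Functions in $H^1_c$ are understood to satisfy the Dirichlet part
of \eqref{bc}. We set $\TT_Ru(y,z)=u(y,z-R)$, so that
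$\|\TT_Ru\|_c^2=e^{cR}\|u\|_c^2$. The value of $C$ is not fixed.

\section{Variational formulation and main results}\label{s:main}

When the diffusivities are equal, we rescale $t$ and $V$ so that $D=I$. In
the frame moving with speed $c>0$, equation \eqref{pde} then becomes
\begin{equation}\label{pdec}
u_t=\cE_c(u):=\Delta u+cu_z-\nabla_uV(u,y).
\end{equation}
This is the gradient flow in $L^2_c$ of the functional (see
\cite{fm,heinze,m04})
\[
\Phi_c[u]=\int_\Sigma e^{cz}\Big(\frac12|\nabla u|^2+V(u,y)\Big)\,dy\,dz.
\]
A bounded non-zero solution $\bar u\in H^1_c$ of \eqref{trav} and \eqref{bc}
is called a \emph{variational traveling wave}. For general $D$ the $j$th
component calls for the weight $e^{cz/d_j}$, and there is no common weight.

For any $D$, define the leading edge and the upper speed of a solution by
\[
R_\delta(t)=\sup\Big\{z:\ \max_{y\in\overline\Omega}|u(y,z,t)|\geq\delta\Big\},
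\qquad
c^*=\sup_{\delta>0}\,\limsup_{t\to\infty}\frac{R_\delta(t)}t,
\]
with $\sup\varnothing=-\infty$. Let $\nu_0$ be the lowest eigenvalue of
$-D\Delta_y+\nabla_u^2V(0,y)$ in $\Omega$ under \eqref{bc}. The hypotheses
used below are listed in Sec.~\ref{s:prel}. In brief, (H1) says that $u=0$
is an equilibrium, and (H2) that the solution is bounded and has steep
initial data.

\begin{Theorem}\label{t:main}
Let $m\geq2$, and take Neumann boundary conditions or $\Sigma=\R$. The
following properties of $D$ are equivalent.
\begin{enumerate}
\item[(a)] $d_1=\dots=d_m$.
\item[(b)] Whenever $V$ and $u$ satisfy (H1), (H2), $\nu_0>0$ and $c^*>0$,
the limit of $R_\delta(t)/t$ as $t\to\infty$ exists for all small $\delta>0$.
\item[(c)] For all such $V$ and $u$ and all small $\delta>0$, every locally
uniform limit point of $\TT_{-R_\delta(t)}u(t)$ as $t\to\infty$ is the
profile of a traveling wave.
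\end{enumerate}
\end{Theorem}

Both directions hold in much stronger forms. For $D=I$ the state $u=0$ may
be unstable, and any of the conditions \eqref{bc} is allowed. Let
$c_0=2\sqrt{\max(-\nu_0,0)}$ be the linear spreading speed.

\begin{Theorem}\label{t:equal}
Let $D=I$ and assume (H1), (H2). Then $c^*<\infty$, and $c^*>c_0$ if and only
if $\Phi_a[u(t)]<0$ for some $a>c_0$ and $t\geq0$. In this case the following
hold with $c=c^*$.
\begin{enumerate}
\item[(i)] There are a function $R\in C^1$ and a compact connected set
$\mathcal K\subset H^2_c$ of variational traveling waves of speed $c$, such
that
\[
R'(t)\to c,\qquad
\mathrm{dist}_{H^2_c}\big(\TT_{-R(t)}u(t),\mathcal K\big)\to0
\qquad\text{as }t\to\infty.
\]
Every element of $\mathcal K$ is a limit point of $\TT_{-R(t)}u(t)$, and
$R_\delta(t)=R(t)+O(1)$ for each small $\delta>0$.
\item[(ii)] If some $\bar u\in\mathcal K$ satisfies (N1)--(N3), then for some
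$R_\infty\in\R$ and $\gamma>0$
\[
\|\TT_{-ct-R_\infty}u(t)-\bar u\|_{H^2_c}\leq Ce^{-\gamma t}\qquad(t\geq1).
\]
\end{enumerate}
\end{Theorem}

For unequal diffusivities we use potentials and solutions independent of
$y$. They are solutions in every cylinder with Neumann conditions. Given
$v\in\R^m$, let $\cX_v$ be the set of continuous $u:\R\to\R^m$ with
$u\in H^1(0,\infty)$ and $u-v\in H^1(-\infty,0)$, with the $H^1(\R)$
distance. We write an arbitrary scalar equation of order $k$,
\begin{equation}\label{ode}
q^{(k)}=F(q,\dot q,\dots,q^{(k-1)}),
\end{equation}
as $\dot Q=\cF(Q):=(Q_2,\dots,Q_k,F(Q))$, where $Q_1=q$.

\begin{Theorem}\label{t:univ}
Suppose that the $d_j$ are not all equal. Let $k\geq1$ and
$F\in C^1(\R^k)$, let $B\subset\R^k$ be a closed ball, and let $\theta>0$.
Then there exist
\begin{itemize}
\item a polynomial $V(u)$ with non-degenerate local minima at $0$ and at a
point $v$, where $V(v)<V(0)=0$;
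\item a $C^1$ vector field $\cG$ and a $C^1$ function $h$ on $\R^k$ with
\[
\|\cG-\cF\|_{C^1(B)}+\max_{Q\in B}|h(Q)-Q_1|\leq\theta;
\]
\item numbers $\eps,\varsigma>0$ with $\varsigma|h|\leq\frac12$ on $B$;
\item a continuous family $(U_Q)_{Q\in B}$ in $\cX_v$, no two members of
which are translates of each other,
\end{itemize}
with the following properties.
\begin{enumerate}
\item[(i)] For every solution of $\dot Q=\cG(Q)$ in $B$, the function
\begin{equation}\label{front}
u(z,t)=U_{Q(\eps t)}(z-R(t)),\qquad R'(t)=1+\varsigma\,h(Q(\eps t)),
\end{equation}
solves \eqref{pde}.
\item[(ii)] Let $\cO\subset\R^k$ be an open set whose forward orbits under
$\cG$ lie in $B$. Then there is an open subset of $\cX_v$, containing all
$U_Q$ with $Q\in\cO$, in which every datum generates a solution that differs
from one of the fronts \eqref{front} with $Q(0)\in\cO$ by $o(1)$ in
$L^\infty(\R)$ as $t\to\infty$.
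\end{enumerate}
The same conclusions hold for every potential sufficiently close to $V$ in
$C^4$ on a large ball, with $0$ and $v$ replaced by the nearby minima.
\end{Theorem}

Thus the rescaled deviation of the front velocity from $1$ follows
\eqref{ode} with any prescribed accuracy, on an attracting family of fronts.
Particular choices of $F$ give the following.

\begin{Corollary}\label{c:ex}
If the $d_j$ are not all equal, each of the following occurs for some
polynomial $V$ with non-degenerate local minima at $0$ and $v$.
\begin{enumerate}
\item[(i)] All solutions from a non-empty open subset of $\cX_v$ converge
uniformly to fronts whose shape is periodic in time and is at no time a
traveling wave profile.
\item[(ii)] All solutions from a non-empty open subset of $\cX_v$ satisfy
\[
0<\liminf_{t\to\infty}\frac{R_\delta(t)}t<
\limsup_{t\to\infty}\frac{R_\delta(t)}t\qquad(0<\delta<|v|).
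\]
\item[(iii)] The dynamics of fronts modulo translations contains a suspended
Smale horseshoe.
\end{enumerate}
The phenomena (i) and (iii) persist under all $C^4$-small perturbations
of $V$.
\end{Corollary}

By the last statement, no genericity assumption on $V$ can restore
convergence when the diffusivities differ. The potentials are constructed
for the purpose and depend on $D$, and we make no claim about any particular
physical model. We also do not treat the pulled regime $c^*\leq c_0$.

Let us compare these results with the literature. For $\Sigma=\R$, Theorem
\ref{t:equal}(i) is essentially the main result of \cite{obr}, which follows
\cite{risler}. As in \cite{gr,gj,obr}, we determine the speed by considering
$\Phi_a$ for a range of $a$; the role of the sign of $\Phi_a$ goes back to
\cite{m04}. What is new in the proof is the choice of $R(t)$ in \eqref{defR}.
It yields compactness without a phase space analysis of \eqref{trav}, which
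is what allows us to work in cylinders. Part (ii) is the counterpart for
systems of \cite[Theorem 1]{mn}. It requires nothing of the data behind the
front, but it does not assert that the limit minimizes $\Phi_c$.

Fronts with complicated motion are known when no gradient structure is
imposed; see \cite{vv} and, for singularly perturbed multi-component systems
of FitzHugh-Nagumo type, \cite{chr}. Realizing vector fields on invariant
manifolds is a method of Pol\'a\v cik \cite{pol}, developed for systems by
Vakulenko \cite{vak}, who also used sums of ridge functions. Reduction to
ordinary differential equations by means of small diffusion across necks
appears in \cite{fusco,cp}. Corollary \ref{c:ex}(ii) rests on Bowen's example
of a heteroclinic cycle \cite{takens}. The point of Theorem \ref{t:univ} is
that all equations \eqref{ode} are obtained within spatially homogeneous
gradient systems with two components and any prescribed $d_1\neq d_2$.

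\section{Preliminaries}\label{s:prel}

Our standing hypotheses are the following.

\begin{description}
\item[(H1)] $V\in C^3(\R^m\times\overline\Omega)$, $V(0,y)=0$ and
$\nabla_uV(0,y)=0$.
\item[(H2)] $u$ is a bounded classical solution of \eqref{pde}, \eqref{bc}
for $t>0$, whose initial datum lies in $W^{1,\infty}(\Sigma)\cap H^1_c$ for
every $c>0$.
\end{description}

The weighted condition holds, for instance, if the datum vanishes for large
$z$. In Theorem \ref{t:equal}(ii) we use three non-degeneracy conditions on a
variational traveling wave $\bar u$ of speed $c$. The first two correspond to
those of \cite{mn}. The third is automatic for the monotone scalar waves
considered there.

\begin{description}
\item[(N1)] $\bar u(\cdot,z)\to v$ uniformly as $z\to-\infty$, and the lowest
eigenvalue $\tilde\nu_0$ of $-\Delta_y+\nabla_u^2V(v(y),y)$ satisfies
$c^2+4\tilde\nu_0>0$.
\item[(N2)] Problem \eqref{trav}, \eqref{bc} with speed $c$ has no bounded
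solution $v+w$ with $0\neq w\in H^1_c$.
\item[(N3)] Every solution in $H^1_c$ of the linearization of \eqref{trav},
\eqref{bc} at $\bar u$ is a multiple of $\bar u_z$.
\end{description}

Let $D=I$ and assume (H1), (H2). We recall some standard facts
\cite{henry,lunardi}. The operator $\Delta+c\partial_z$ with \eqref{bc} is
self-adjoint in $L^2_c$, and on its domain
\begin{equation}\label{ell}
\|w\|_{H^2_c}\leq C\big(\|\Delta w+cw_z\|_c+\|w\|_c\big).
\end{equation}
Since $u$ is bounded, we may take $\nabla_uV$ globally Lipschitz. After a
shift of time, $\nabla u$ is bounded and
$u\in C([0,\infty);H^2_c)\cap C^1([0,\infty);L^2_c)$ for all $c>0$. Every
function $\tilde u(t)=\TT_{R-ct}u(t)$ solves \eqref{pdec}, and for $s\leq t$
\begin{equation}\label{energy}
\Phi_c[\tilde u(s)]-\Phi_c[\tilde u(t)]=\int_s^t\|\tilde u_t\|_c^2,
\qquad
\|\tilde u_t(t)\|_c\leq e^{C(t-s)}\|\tilde u_t(s)\|_c.
\end{equation}
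The second estimate is Gronwall's inequality for difference quotients in
time. We write
\[
N_c(t)=\|u(t)\|_c^2,\qquad E_c(t)=\Phi_c[u(t)].
\]
By \eqref{energy}, $e^{-c^2t}E_c(t)$ is non-increasing.

\begin{Lemma}\label{l:basic}
There is $K>0$ such that, for all $c>0$ and $0<\delta\leq1$, with
$\kappa(c,\delta)=c^2/4+\nu_0-K\delta$ and $C=C(c,\delta)$,
\begin{gather}
2E_c\geq\kappa(c,\delta)N_c-Ce^{cR_\delta},\label{i1}\\
N_c'\leq\big(c^2-2\kappa(c,\delta)\big)N_c+Ce^{cR_\delta},\label{i2}\\
e^{cR_\delta}\leq CN_c.\label{i3}
\end{gather}
\end{Lemma}

\begin{proof}
Expanding $\|w_z+\frac c2w\|_c^2\geq0$ gives
$\|w_z\|_c^2\geq\frac{c^2}4\|w\|_c^2$. Hence
\begin{equation}\label{poinc}
\int_\Sigma e^{cz}\big(|\nabla w|^2+\nabla_u^2V(0,y)w\cdot w\big)
\geq\Big(\frac{c^2}4+\nu_0\Big)\|w\|_c^2.
\end{equation}
Testing \eqref{pde} with $e^{cz}u$, we find
\begin{equation}\label{Nprime}
N_c'=c^2N_c-2\int_\Sigma e^{cz}\big(|\nabla u|^2+\nabla_uV(u,y)\cdot u\big).
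\end{equation}
Both $2V(u,y)$ and $\nabla_uV(u,y)\cdot u$ differ from
$\nabla_u^2V(0,y)u\cdot u$ by at most $K\delta|u|^2$ for $z>R_\delta$, and by
a bounded amount elsewhere. This proves \eqref{i1} and \eqref{i2}. Since
$\nabla u$ is bounded, $|u|\geq\delta/2$ in a neighborhood of fixed size of
any point where $|u|\geq\delta$. This proves \eqref{i3}.
\end{proof}

For unequal diffusivities we need the invariant manifold theorem in the
following form \cite[Sec.~6.1]{henry}.

\begin{Proposition}\label{p:im}
Let $A$ generate an analytic semigroup on a Hilbert space $\cH^0$, and let
$\cH^1$ be its fractional power space of order $\frac12$, with an equivalent
Hilbert norm. Suppose that
\begin{equation}\label{semi}
\|e^{tA}b\|_{\cH^1}\leq Me^{-\gamma t}
\min\big\{\|b\|_{\cH^1},\,t^{-1/2}\|b\|_{\cH^0}\big\}\qquad(t>0),
\end{equation}
with $\gamma>0$. Let $f_1:\R^N\times\cH^1\to\R^N$ and
$f_2:\R^N\times\cH^1\to\cH^0$ be bounded, with bounded uniformly continuous
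derivatives, and let $\|\partial_xf_1\|\leq\gamma/4$ and
$\|\partial_bf_1\|\leq M$. There is $C=C(M,\gamma)$ such that, if
$\|f_2\|_{C^1}\leq1/C$, the system
\[
x'=f_1(x,b),\qquad b'=Ab+f_2(x,b)
\]
has an invariant $C^1$ graph $b=\psi(x)$ with
$\|\psi\|_{C^1}\leq C\|f_2\|_{C^1}$. For each solution starting close enough
to the graph there is a solution $(\bar x,\psi(\bar x))$ on it with
\begin{equation}\label{phase}
|x(t)-\bar x(t)|+\|b(t)-\psi(\bar x(t))\|_{\cH^1}
\leq Ce^{-\gamma t/2}\|b(0)-\psi(x(0))\|_{\cH^1}.
\end{equation}
\end{Proposition}

\section{Convergence for equal diffusivities}\label{s:equal}

In this section $D=I$. We begin with a gradient inequality. It takes the
place of the barriers which control the region behind the front in
\cite{mn}.

\begin{Lemma}\label{l:grad}
Let $\bar u\in H^2_c\cap W^{1,\infty}$ be a variational traveling wave of
speed $c>c_0$ which satisfies $\Phi_c[\bar u]=0$ and (N1)--(N3). For every
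$M>0$ there are $\varrho,C>0$ such that
\[
|\Phi_c[U]|+\min_{|R|\leq1}\|U-\TT_R\bar u\|_c^2\leq C\|\cE_c(U)\|_c^2
\]
for all $U\in H^2_c$ satisfying \eqref{bc}, $\|U\|_{W^{1,\infty}}\leq M$ and
$\|U-\bar u\|_c\leq\varrho$.
\end{Lemma}

\begin{proof}
For small $\varrho$ the minimum is attained at some $|R|<1$. Replacing $U$ by
$\TT_{-R}U$, we may assume that $w=U-\bar u$ is small and orthogonal to
$\bar u_z$ in $L^2_c$. We have $\cE_c(U)=\Delta w+cw_z-\mathsf Bw$ with the
bounded matrix $\mathsf B=\int_0^1\nabla_u^2V(\bar u+sw,y)\,ds$. Therefore
\begin{equation}\label{test}
\int_\Sigma e^{cz}\big(|\nabla w|^2+\mathsf Bw\cdot w\big)
\leq\|\cE_c(U)\|_c\|w\|_c.
\end{equation}
Since $\bar u$ is a critical point, $|\Phi_c[U]|\leq C\|w\|_{H^1_c}^2$. In
view of \eqref{test}, it is enough to prove $\|w\|_c\leq C\|\cE_c(U)\|_c$.

Suppose instead that $0<\|w_l\|_c\to0$ and $\|\cE_c(U_l)\|_c=o(\|w_l\|_c)$
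along a sequence. The Lipschitz bound gives $w_l\to0$ locally uniformly. By
\eqref{test}, $w_l/\|w_l\|_c$ is bounded in $H^1_c$. Its weak limits solve the
linearized problem and are orthogonal to $\bar u_z$, so they vanish by (N3).
Thus $w_l/\|w_l\|_c\to0$ in $L^2(\Omega\times(-L,L))$ for every $L$.

Let $3\kappa=c^2/4+\min(\nu_0,\tilde\nu_0)>0$. Take smooth $\chi_\pm(z)$ with
$\chi_+^2+\chi_-^2=1$ and $\chi_\pm=1$ for $\pm z>1$. Apply \eqref{poinc} to
$\chi_+w$, and its analog at $v$ to $\chi_-w$. Since $\bar u$ tends uniformly
to $0$ and $v$ at the two ends, for some $L$ we obtain
\[
\int_\Sigma e^{cz}\big(|\nabla w|^2+\nabla_u^2V(\bar u,y)w\cdot w\big)
\geq2\kappa\|w\|_c^2-C\int_{\{|z|<L\}}|w|^2.
\]
Fix $\delta>0$ so that $|\mathsf B-\nabla_u^2V(\bar u,y)|\leq\kappa$ wherever
$|w|\leq\delta$, and let $z_l=\sup\{z:\max_y|w_l|\geq\delta\}$. Then
\eqref{test} gives $(\kappa-o(1))\|w_l\|_c^2\leq Ce^{cz_l}$. In particular
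$z_l>-\infty$. As in \eqref{i3}, $e^{cz_l}\leq C\|w_l\|_c^2$, so
$z_l\to-\infty$.

The functions $\TT_{-z_l}w_l$ are therefore bounded in
$H^1_c\cap W^{1,\infty}$, their maximum modulus at $z=0$ is $\delta$, and
$\|\cE_c(\TT_{-z_l}U_l)\|_c\to0$. A subsequence converges locally uniformly to
a non-zero $w\in H^1_c$, and $v+w$ is a bounded solution of \eqref{trav},
\eqref{bc}. This contradicts (N2).
\end{proof}

\medskip
\emph{Proof of Theorem \ref{t:equal}.} There are five steps.

\paragraph{Step 1}
We first identify the speed. Let $a>0$. If $E_a(t)\geq0$ for all $t$, then
\eqref{energy} and the Cauchy-Schwarz inequality give
\[
\|\TT_{-at}u(t)\|_a\leq\|u(0)\|_a+\sqrt{tE_a(0)}.
\]
Hence $N_a(t)\leq C(1+t)e^{a^2t}$, and $c^*\leq a$ by \eqref{i3}. Since
$E_a\geq(a^2/8-C)N_a$ with $C$ independent of $a$, this shows that
$c^*<\infty$.

Conversely, let $a>c_0$ and $E_a(t_0)<0$. Then
$E_a(t)\leq e^{a^2(t-t_0)}E_a(t_0)$ for $t\geq t_0$. By \eqref{i1},
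$R_\delta(t)\geq at-C$ for $t\geq t_0$ whenever $\kappa(a,\delta)\geq0$. In
particular $c^*\geq a$. This proves the equivalence in the theorem.

From now on let $c=c^*>c_0$. We have shown that $R_\delta(t)/t\to c$ for all
small $\delta$, and that
\begin{equation}\label{signs}
E_a(t)<0\ \text{ for large $t$, if }c_0<a<c;\qquad
E_c(t)\geq0\ \text{ for all }t.
\end{equation}
The last inequality follows from $E_a(t)\geq0$ for $a>c$ by letting
$a\downarrow c$.

\paragraph{Step 2}
We now choose the moving frame. Since $c^2/4+\nu_0>0$, we can fix $b>c$, a
small $\delta>0$ and $c_1\in(0,c)$ with $b^2-2\kappa(b,\delta)\leq bc_1$.
Define $R$ by
\begin{equation}\label{defR}
\frac d{dt}e^{bR}=bc_1e^{bR}+N_c^{b/c},\qquad R(0)=0.
\end{equation}
Put $U(t)=\TT_{-R(t)}u(t)$ and $r(t)=\|U(t)\|_c^2$, so that
\begin{equation}\label{Rprime}
R'=c_1+b^{-1}r^{b/c}.
\end{equation}
By \eqref{i2} and \eqref{i3}, $N_b'\leq bc_1N_b+CN_c^{b/c}$. Comparison with
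\eqref{defR} gives $N_b\leq Ce^{bR}$. Thus $\|U\|_b$ is bounded, and
$R_\delta\leq R+C$ for each $\delta$. As $U$ is uniformly bounded, $r$ and
$R'$ are bounded too.

Since $R$ increases, integration of \eqref{Nprime} gives
$\int_{t-1}^t\|\nabla u\|_b^2\leq Ce^{bR(t)}$. So $E_b(s)\leq Ce^{bR(t)}$ for
some $s\in[t-1,t]$, and then $E_b(t)\leq Ce^{bR(t)}$ by \eqref{energy}. We
conclude that
\begin{equation}\label{tight}
\sup_{t\geq1}\big(\|U(t)\|_{H^1_b}+\|U(t)\|_{W^{1,\infty}}\big)<\infty.
\end{equation}

\paragraph{Step 3}
Next we show that the dissipation vanishes in this frame. For
$c/2\leq a<c$, the difference $|e^{cz}-e^{az}|$ is at most $C(c-a)e^{bz}$
for $z>0$ and at most $C(c-a)e^{cz/4}$ for $z<0$. By \eqref{tight},
\[
|\Phi_c[U(t)]-\Phi_a[U(t)]|\leq C(c-a)\qquad(t\geq1).
\]
Letting $a\uparrow c$ and using \eqref{signs}, we obtain $\Phi_c[U(t)]\to0$.

Apply \eqref{energy} to $\tilde u(s)=\TT_{-R(t)-c(s-t)}u(s)$, whose energy is
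non-negative. This gives
\begin{equation}\label{point}
\|\cE_c(\tilde u(t+1))\|_c^2\leq C\int_t^{t+1}\|\tilde u_s\|_c^2\,ds
\leq C\Phi_c[\tilde u(t)].
\end{equation}
Here $\tilde u(t)=U(t)$, and $U(t+1)$ is a translate of $\tilde u(t+1)$ by a
bounded amount. Hence $\|\cE_c(U(t))\|_c\to0$.

\paragraph{Step 4}
We check that the front does not escape from the frame. From
$U_t=\cE_c(U)+(R'-c)U_z$, \eqref{Rprime} and Step 3 we get
\[
r'=c(c-R')r+o(1)=cr\big(c-c_1-b^{-1}r^{b/c}\big)+o(1).
\]
The main term is positive for $0<r<r_*:=(b(c-c_1))^{c/b}$ and negative for
$r>r_*$. Thus $r\to0$ or $r\to r_*$. In the first case $R'\to c_1<c$, which
is incompatible with $R_\delta\leq R+C$ and Step 1. So $r\to r_*$ and
$R'\to c$. For small $\delta$, \eqref{i1} now yields
\[
Ce^{c(R_\delta-R)}\geq\kappa(c,\delta)r-2\Phi_c[U]\to\kappa(c,\delta)r_*>0,
\]
and therefore $R_\delta=R+O(1)$.

By \eqref{tight} and $b>c$, the family $U(t)$ is precompact in $L^2_c$. By
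Step 3 and \eqref{ell}, convergence in $L^2_c$ along a sequence
$t_l\to\infty$ implies convergence in $H^2_c$. The set $\mathcal K$ of limit
points is thus compact and connected, and attracts $U(t)$. Its elements lie
in $W^{1,\infty}$ and satisfy $\cE_c(\bar u)=0$, $\Phi_c[\bar u]=0$ and
$\|\bar u\|_c^2=r_*$. This proves (i).

\paragraph{Step 5}
To prove (ii), choose $t_0$ so that $\|U(t_0)-\bar u\|_c$ and
$\Phi_c[U(t_0)]$ are small. Let $\tilde u(t)=\TT_{-R(t_0)-c(t-t_0)}u(t)$ and
$e(t)=\Phi_c[\tilde u(t)]\geq0$. As long as
$\|\tilde u-\bar u\|_c\leq\varrho$, Lemma \ref{l:grad} gives
$e\leq C\|\tilde u_t\|_c^2=-Ce'$. Hence $e$ decays exponentially and
$\|\tilde u_t\|_c\leq-C(\sqrt e)'$. (If $e$ reaches zero, $\tilde u$ is
stationary from then on.) The length of the trajectory in $L^2_c$ is thus at
most $C\sqrt{e(t_0)}$, so it never leaves the $\varrho$-neighborhood of
$\bar u$, and it converges exponentially in $L^2_c$. By \eqref{point},
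$\|\cE_c(\tilde u)\|_c$ also decays exponentially, and \eqref{ell} gives
exponential convergence in $H^2_c$. By Lemma \ref{l:grad}, the limit is a
translate of $\bar u$. \qquad\endproof

\section{Local dynamics for unequal diffusivities}\label{s:local}

From now on $d_1\neq d_2$ and $\Sigma=\R$. If $m>2$, we add
$\frac12\sum_{j\geq3}u_j^2$ to the potential. These components only enlarge
the exponentially stable part of the linearization, and we omit them from
the notation.

Let $N\geq2$, $\mu>0$, $\tau_1=0$ and $\tau_2,\dots,\tau_N\geq0$, and let
$G_1,\dots,G_N$ be smooth functions. Denote by $\mathcal C$ the vector field
on $\R^N$ given by
\begin{equation}\label{casc}
\dot x_i=-\mu x_i+\tau_ix_{i-1}-S(x),\qquad S(x)=\sum_{l=1}^NG_l(x_l).
\end{equation}

\begin{Proposition}\label{p:casc}
The statement of Theorem \ref{t:univ} holds with $\R^k$, $\cF$ and the
function $Q_1$ replaced by $\R^N$, $\mathcal C$ and $S$.
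\end{Proposition}

The idea is to start from two uncoupled scalar fronts of speed $1$, the first
of which is a staircase with $N$ weakly interacting steps. The variable $x_i$
is the displacement of the $i$th step relative to the second front. A coupling
potential exerts equal and opposite local forces on the two fronts. These
forces, however, are averaged against the different weights $e^{z/d_1}$ and
$e^{z/d_2}$, so their net effects can be prescribed independently.

\paragraph{The uncoupled fronts}
Fix $\lambda>\max(1/d_1,1/d_2)$ and a small $\iota>0$. Set $M_i=\iota^i$,
\[
\kappa_i=(\tau_i+\iota)M_i\quad(2\leq i\leq N),\qquad\kappa_1=\kappa_{N+1}=0,
\]
and $L=2N+3$. The intervals $J_i=(2i-1,2i)$, $2\leq i\leq N$, will be called
necks. Their complement has components $I_1,\dots,I_N$, with
$[2i,2i+1]\subset I_i$. Choose smooth positive functions $\rho_0$ and
$\rho_2$ with
\[
\int_{I_i}\rho_0=M_i,\qquad\int_\R\rho_2=1,
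\]
which on each of the half-lines $|z|\geq L$ are constant multiples of
$e^{z/d_1-2\lambda|z|}$ and $e^{z/d_2-2\lambda|z|}$, respectively. Let $\beta$
be a smooth function which is positive on $(0,1)$, zero elsewhere, and
monotone on each side of $\frac12$. For small $\eps>0$ define
\[
\rho_1=\rho_0\exp\Big(-\sum_{i=2}^N\vartheta_i\,\beta(z-2i+1)\Big),
\quad\text{with $\vartheta_i>0$ such that}\quad
\int_{J_i}\frac{dz}{\rho_1}=\frac{d_1}{\eps\kappa_i}.
\]
As $\eps\to0$ we have $\vartheta_i\to\infty$, and hence
$\int_{J_i}\rho_1\to0$. Outside the necks $\rho_1$ does not depend on $\eps$.

For $j=1,2$ put
\[
p_j=\big(\rho_je^{-z/d_j}\big)^{1/2},\qquad
\phi_j(z)=\int_z^\infty p_j,\qquad v_j=\int_\R p_j,
\]
and define $W_j$ on $[0,v_j]$ by
\begin{equation}\label{W}
W_j'(\phi_j)=d_j\phi_j''+\phi_j',\qquad W_j(0)=0.
\end{equation}
Near $0$ and $v_j$ the function $W_j$ is quadratic, with a critical point
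there and second derivative $d_j\lambda^2-\lambda>0$ and
$d_j\lambda^2+\lambda>0$, respectively. We extend it to $\R$ by these
quadratics. Multiplying \eqref{W} by $\phi_j'$ and integrating gives
$W_j(v_j)=-\int p_j^2<0$.

Thus $\phi_j$ is a front of speed $1$ for the potential $W_j$. The
linearization $d_j\partial_z^2+\partial_z-W_j''(\phi_j)$ annihilates $p_j$,
and therefore maps $p_j\xi$ to $p_jA_j\xi$, where
\[
A_j\xi=\frac{d_j}{\rho_j}(\rho_j\xi')'.
\]
The operator $-A_j$ is self-adjoint in $L^2(\rho_j\,dz)$, with form
$a_j(\xi,\tilde\xi)=d_j\int\rho_j\xi'\tilde\xi'$.

Let $\chi_i$ be the continuous function which equals $\delta_{il}$ on $I_l$
and has $\rho_1\chi_i'$ constant on each neck. The choice of $\vartheta_i$
gives
\begin{equation}\label{form}
a_1\Big(\sum_ix_i\chi_i,\xi\Big)
=\eps\sum_{i=2}^N\kappa_i(x_i-x_{i-1})\big(\xi(2i)-\xi(2i-1)\big).
\end{equation}
Fix smooth $\omega_j>0$ with $\omega_j=1$ on $[0,2N+1]$ and
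$\omega_j=e^{-z/d_j}$ for $|z|\geq L$. Let
\[
\cH_j^0=L^2(\rho_j\omega_j\,dz),\qquad\cH_j^1=H^1(\rho_j\omega_j\,dz).
\]
For fixed $\eps$, multiplication by $p_j$ is an isomorphism of these spaces
onto $L^2(\R)$ and $H^1(\R)$. The weighted norms are used because they give
bounds uniform in $\eps$.

\begin{Lemma}\label{l:lin}
For small $\eps$, the operator $A_1$ has a spectral projection $P_1$ of rank
$N$ such that the functions $e_i=P_1\chi_i$ satisfy
\begin{equation}\label{ei}
\|e_i-\chi_i\|_{H^1(\rho_1dz)}\leq C\eps,\qquad
a_1(e_i,e_l)=a_1(\chi_i,\chi_l)+O(\eps^2).
\end{equation}
Let $P_2\xi=\int\rho_2\xi$. Then $P_j:\cH_j^0\to\cH_j^1$ is bounded, and
\eqref{semi} holds for $A_j$ on $\ker P_j$. All constants are independent of
$\eps$.
\end{Lemma}

\begin{proof}
Enlarge $I_i$ to an interval $\hat I_i$ by adding the adjacent halves of the
necks. We claim that
\begin{equation}\label{hardy}
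\int_{\hat I_i}\rho_1|\xi-\xi(2i)|^2\leq C\int_{\hat I_i}\rho_1|\xi'|^2.
\end{equation}
If $z\in\hat I_i\cap[-L,L]$ and $z'$ lies between $z$ and $2i$, then
$\rho_1(z)\leq C\rho_1(z')$ by the monotonicity of $\beta$. So on this part
\eqref{hardy} follows from the Cauchy-Schwarz inequality. On the two tails it
follows from Hardy's inequality for an exponentially decaying weight.

By \eqref{hardy} and the min-max principle, there is $\gamma_0>0$,
independent of $\eps$, such that the spectral projection $P_1$ of $-A_1$ for
$[0,\gamma_0)$ has rank at most $N$. For $r_i=\chi_i-e_i$, \eqref{form} gives
\[
\|r_i\|_{H^1(\rho_1dz)}^2\leq Ca_1(r_i,r_i)=Ca_1(\chi_i,r_i)
\leq C\eps\|r_i\|_{H^1(\rho_1dz)}.
\]
Since $a_1(e_i,r_l)=0$, this proves \eqref{ei}. It follows that
\begin{equation}\label{gram}
\int\rho_1e_ie_l=M_i\delta_{il}+o(1),\qquad\int\rho_1e_i=M_i+o(1).
\end{equation}
So $P_1$ has rank $N$, and the corresponding eigenvalues are $O(\eps)$. The
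same argument without necks shows that zero is a simple isolated eigenvalue
of $A_2$.

We now pass to $\cH_j^0$ and drop the index $j$. For $|z|\geq L$ the operator
$A$ has constant coefficients. There a normalized eigenfunction in the range
of $P$ is a bounded multiple of an exponential with exponent $O(\eps)$,
because the other solution is not in $L^2(\rho\,dz)$. As $\lambda>1/d$, these
eigenfunctions are bounded in $\cH^1$ and in $L^2(\rho\omega^{-1}dz)$. Thus
$P:\cH^0\to\cH^1$ is uniformly bounded.

The operator $A$ differs by $d(\omega'/\omega)\partial_z$ from the
self-adjoint operator $d(\rho\omega)^{-1}\partial_z\rho\omega\partial_z$ in
$\cH^0$, whose form domain is $\cH^1$. Since $\omega'/\omega$ is bounded, $A$
generates an analytic semigroup on $\cH^0$ with fractional power space
$\cH^1$, and \eqref{semi} holds uniformly for $t\leq1$. By density, this
semigroup commutes with $P$. It remains to prove uniform exponential decay in
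$\cH^0$ on $\ker P$. We have
\[
\int\rho\omega\,\xi A\xi=-d\int\rho\omega|\xi'|^2+\frac d2\int(\rho\omega')'\xi^2.
\]
The coefficient $\frac d2(\rho\omega')'$ vanishes on the necks and equals
$\pm\lambda p^2$ for $\pm z\geq L$, where $\rho\omega=p^2$. On the right tail
$p\xi'=(p\xi)'+\lambda p\xi$, so
\[
\int_L^\infty p^2|\xi'|^2\geq\lambda^2\int_L^\infty p^2\xi^2-\lambda p(L)^2\xi(L)^2.
\]
We estimate the boundary term by the trace inequality on $[L-1,L]$. With
$\gamma_1=\min(\lambda,d\lambda^2-\lambda)$, and with $\Pi$ a large constant
times the indicator of $[-L,L]$, it follows that $\tilde A=A-\Pi$ satisfies
$\|e^{t\tilde A}\|_{\cH^0\to\cH^0}\leq e^{-\gamma_1t}$. If $P\xi=0$, Duhamel's
formula gives
\begin{align*}
e^{tA}\xi&=(1-P)e^{t\tilde A}\xi+\int_0^te^{(t-s)A}(1-P)\Pi e^{s\tilde A}\xi\,ds,\\
e^{tA}\xi&=e^{t\tilde A}\xi+\int_0^te^{(t-s)\tilde A}\,\Pi e^{sA}\xi\,ds.
\end{align*}
On $[-L,L]$ the norms of $\cH^0$ and $L^2(\rho\,dz)$ are uniformly
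equivalent. The first formula and the spectral gap in $L^2(\rho\,dz)$ show
that $\Pi e^{tA}\xi$ decays exponentially. The second formula then gives the
decay in $\cH^0$.
\end{proof}

\medskip
\emph{Proof of Proposition \ref{p:casc}.} We choose $\iota$ first, then
$\eps$, and then a third small parameter $\eta$.

\paragraph{Step 1}
We define the coupling. Since $d_1\neq d_2$, there are
$b_{i1},b_{i2}\in C_0^\infty(2i,2i+1)$ with
\begin{equation}\label{dual}
\int b_{ij}(z)\,e^{z/d_l}\,dz=\delta_{jl}\qquad(j,l=1,2).
\end{equation}
This is the only use of the assumption $d_1\neq d_2$. Choose
$g\in C_0^\infty(\R^2)$, supported in $\bigcup_i(2i,2i+1)\times\R$, such that
\[
g_s(z,s)=\sum_{i=1}^N\Big(M_i(\mu-\tau_i)\,b_{i1}(z)\,s+b_{i2}(z)\,G_i(s)\Big)
\qquad\text{for }|s|\leq1+\max_{x\in B}|x|.
\]
With $\zeta_j=\phi_j^{-1}(u_j)$, let
\begin{equation}\label{V}
V(u)=W_1(u_1)+W_2(u_2)+\eps\eta^2\,g\Big(\zeta_2,\frac{\zeta_2-\zeta_1}\eta\Big).
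\end{equation}
The last term has compact support in $(0,v_1)\times(0,v_2)$ and is extended
by zero. Thus $V$ is smooth, $0$ and $v=(v_1,v_2)$ are non-degenerate local
minima, and $V(v)<V(0)=0$.

\paragraph{Step 2}
We look for solutions of the form
\begin{equation}\label{ansatz}
u_j(z,t)=(\phi_j+\eta p_j\xi_j)(z-X(t),t),\qquad X'=1+\eta\sigma,\qquad P_2\xi_2=0.
\end{equation}
By \eqref{W}, equation \eqref{pde} is equivalent to
\begin{align}
\partial_t\xi_j={}&A_j\xi_j+\eps K_j^\eta(\xi)-\sigma
+\eta\sigma\frac{(p_j\xi_j)_z}{p_j}\nonumber\\
&-\frac{W_j'(\phi_j+\eta p_j\xi_j)-W_j'(\phi_j)-\eta W_j''(\phi_j)p_j\xi_j}{\eta p_j},
\label{xi}
\end{align}
where, with $g$ evaluated as in \eqref{V},
\[
K_1^\eta=-\frac{g_s}{p_1(z)p_1(\zeta_1)},\qquad
K_2^\eta=\frac{g_s+\eta g_z}{p_2(z)p_2(\zeta_2)}.
\]

Fix $\eps$, and let $\xi$ range over a bounded subset of
$\cH_1^1\times\cH_2^1$. Then $p_j\xi_j$ is bounded in $L^\infty$. So for small
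$\eta$ the terms $K_j^\eta$ are supported in a fixed compact set. On this set
$(z-\zeta_j)/\eta$ is a smooth function of $(z,\xi_j,\eta)$ which equals
$\xi_j$ at $\eta=0$. Hence $K^\eta$ tends, as $\eta\to0$, to $K=(K_1,K_2)$
with
\[
K_1(\xi)=-p_1^{-2}g_s(z,\xi_1-\xi_2),\qquad K_2(\xi)=p_2^{-2}g_s(z,\xi_1-\xi_2).
\]
The convergence holds in $C^2$ for maps into $\cH_1^0\times\cH_2^0$. The last
term of \eqref{xi} and the factor $\eta(p_j\xi_j)_z/p_j$ tend to zero in the
same sense.

Applying $P_2$ to the second equation gives a linear equation for $\sigma$,
in which the coefficient of $\sigma$ is close to $-1$. Solving it, we obtain
\begin{equation}\label{xi2}
\partial_t\xi_j=A_j\xi_j+\eps\big(K_j(\xi)-\mathcal S(\xi)\big)+\mathcal R_j(\xi),
\qquad\sigma=\eps\mathcal S(\xi)+\mathcal R_0(\xi),
\end{equation}
where
\[
\mathcal S(\xi)=\int e^{z/d_2}g_s(z,\xi_1-\xi_2)\,dz
\]
and the remainders $\mathcal R_j$ tend to zero in $C^2$ on bounded sets as
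$\eta\to0$. The maps $K$ and $\mathcal S$ are bounded in $C^2$ on bounded sets
uniformly in $\eps$, because $g$ vanishes on the necks.

\paragraph{Step 3}
Write $\xi=(\sum_ix_ie_i,0)+b$ with $b\in\ker P_1\times\ker P_2$. In the
resulting system for $(x,b)$, multiply every term except $Ab$ by a smooth
cutoff function of $|x|^2+\|b\|_{\cH^1}^2$ which equals $1$ on a neighborhood
of $B\times\{0\}$ independent of $\eps$. Take $\eta$ so small that the
remainders are at most $\eps^2$ in $C^2$ on the support of the cutoff. By
Lemma \ref{l:lin}, we are in the setting of Proposition \ref{p:im}, with
$f_1,f_2=O(\eps)$ in $C^1$. For small $\eps$ there is thus an invariant graph
$b=\psi(x)$ with $\|\psi\|_{C^1}=O(\eps)$.

On this graph, by \eqref{ei}, $\xi_1-\xi_2=x_i+O(\eps)$ uniformly on
$[2i,2i+1]$, together with its derivatives in $x$. By \eqref{dual}, for
$x\in B$,
\[
\mathcal S(\xi)=S(x)+O(\eps),\qquad
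\int\rho_1e_iK_1(\xi)=-M_i(\mu-\tau_i)x_i+O(\eps).
\]
Multiply the first equation of \eqref{xi2} by $\rho_1e_i$ and integrate. Using
\eqref{form}, \eqref{ei} and \eqref{gram}, we find
\[
\frac1\eps\frac{dx_i}{dt}=\frac{\kappa_i}{M_i}(x_{i-1}-x_i)
+\frac{\kappa_{i+1}}{M_i}(x_{i+1}-x_i)-(\mu-\tau_i)x_i-S(x)+o(1)
\]
in $C^1(B)$ as $\eps\to0$. Now $\kappa_i/M_i=\tau_i+O(\iota)$ and
$\kappa_{i+1}/M_i=O(\iota)$. So the right-hand side is as close to
$\mathcal C$ in $C^1(B)$ as we wish. We take it as the vector field $\cG$, and
set $h=\sigma/\eps=S+O(\eps)$, $\varsigma=\eps\eta$ and
$U_x=(\phi_j+\eta p_j\xi_j)_{j=1,2}$. This gives property (i).

\paragraph{Step 4}
The constraint in \eqref{ansatz} reads
\[
\int e^{z/d_2}p_2(z)\big(u_2(z+X)-\phi_2(z)\big)\,dz=0.
\]
The $X$-derivative of the left-hand side is continuous in $(u,X)$ and equals
$-1$ at $(\phi,0)$. So for $u$ near $\phi$ in $\cX_v$ the constraint has a
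unique small solution $X$, which is continuous in $u$. If $U_{x'}$ is a
translate of $U_x$, the translation is small for small $\eta$, since both are
close to $\phi$. Hence it is zero, and $x=x'$.

Let $x^0\in\cO$, and take a datum close to $U_{x^0}$. After a small
translation it has the form \eqref{ansatz}, with $(x,b)$ close to
$(x^0,\psi(x^0))$. By \eqref{phase}, the corresponding solution of the cut-off
system stays close to, and converges exponentially to, an orbit on the graph
with $\bar x(0)\in\cO$. That orbit lies over $B$, so the cutoff is never
active, and \eqref{ansatz} solves \eqref{pde}. Since $\sigma$ is Lipschitz in
$\xi$, the difference of the two positions converges, and its limit is
absorbed in $R(0)$. This gives property (ii).

\paragraph{Step 5}
Finally, keep $\eps$ and $\eta$ fixed and replace $V$ by a potential that is
close to it in $C^4$ on a ball containing all the values of $u$ considered
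above. Add to $\phi$ in \eqref{ansatz} a small smooth function which equals
the displacement of the respective minimum for $|z|\geq L$. This adds to the
remainders in \eqref{xi2} terms which are arbitrarily small in $C^2$ on the
support of the cutoff. Steps 3 and 4 therefore apply without change. In
particular, we may replace \eqref{V} by a polynomial with the same values and
gradients at $0$ and $v$. \qquad\endproof

\section{Proof of the main result}\label{s:proof}

We first show that the systems \eqref{casc} contain every equation
\eqref{ode}.

\medskip
\emph{Proof of Theorem \ref{t:univ}.} By approximation in $C^1(B)$, we may
assume that $F$ is a polynomial. Let $\tilde\cF$ be a smooth compactly
supported vector field equal to $\cF$ near $B$. Let $\Lambda$ be its Lipschitz
constant, and put $\mu=4\Lambda+6$.

\paragraph{Step 1}
Introduce $Y_j=(\frac d{ds}+\mu)^{k-j}q$ for $1\leq j\leq k$, where $s$ is the
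time in \eqref{ode}. This is a linear change of variables $Q\mapsto Y$, which
turns \eqref{ode} into
\begin{equation}\label{Y}
\dot Y=(T-\mu)Y+\hat F(Y)\,\mathsf e_1.
\end{equation}
Here $\mathsf e_j$ is the standard basis, $T\mathsf e_j=\mathsf e_{j+1}$ for
$j<k$, and $T\mathsf e_k=0$. The polynomial $\hat F$ expresses
$(\frac d{ds}+\mu)^kq$, so that
\begin{equation}\label{Fhat}
\hat F(Y)=\mu^kQ_1+\ell(\cF(Q)),\qquad
\ell(Q):=\sum_{j=1}^k\binom kj\mu^{k-j}Q_j.
\end{equation}

For each $l$, the powers $(\pi\cdot Y)^l$ with
$\pi\in\{1\}\times(0,\infty)^{k-1}$ span the homogeneous polynomials of degree
$l$. Indeed, a linear functional annihilating them yields a polynomial in
$\pi$ which vanishes on an open cone, hence identically. We can therefore
write
\[
\hat F(Y)=\sum_{\nu=1}^r\hat G_\nu(-\pi^\nu\cdot Y),\qquad r\geq2,
\]
with polynomials $\hat G_\nu$ and vectors $\pi^\nu$ of this form.

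\paragraph{Step 2}
Take $N=rk$, and split $x$ into blocks $x^1,\dots,x^r\in\R^k$. In block $\nu$
choose
\[
\tau_1^\nu=0,\qquad\tau_j^\nu=\pi^\nu_{k-j+2}/\pi^\nu_{k-j+1}\quad(2\leq j\leq k).
\]
Let the function $G_i$ be $\hat G_\nu$ for the last entry of the block and
zero for the other entries. Then \eqref{casc} reads
\[
\dot x^\nu=(T_\nu-\mu)x^\nu-S\,\mathbf 1,\qquad S=\sum_\nu\hat G_\nu(x_k^\nu),
\]
where $\mathbf 1=(1,\dots,1)$, and $T_\nu$ has the entries
$\tau_2^\nu,\dots,\tau_k^\nu$ on the subdiagonal and zeros elsewhere. The
vectors $T_\nu^{j-1}\mathbf 1$, $1\leq j\leq k$, form a basis of $\R^k$, and
their last coordinates are $\pi_j^\nu$. Writing
$x^\nu=-\sum_jY_j^\nu\,T_\nu^{j-1}\mathbf 1$, we obtain
\[
\dot Y^\nu=(T-\mu)Y^\nu+S\,\mathsf e_1,\qquad
S=\sum_\nu\hat G_\nu(-\pi^\nu\cdot Y^\nu).
\]
Let $Z^\nu=Y^\nu-Y^1$ for $\nu\geq2$, and let $Q$ correspond to $Y^1$. When
$Z=0$ we have $S=\hat F(Y^1)$. By \eqref{Y}, in the linear coordinates $(Q,Z)$
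the field $\mathcal C$ becomes
\begin{equation}\label{QZ}
\dot Q=\cF(Q)+\big(S(Q,Z)-S(Q,0)\big)\mathsf e_k,\qquad\dot Z^\nu=(T-\mu)Z^\nu.
\end{equation}

\paragraph{Step 3}
We modify \eqref{QZ} away from $B\times\{0\}$. Replace $\cF$ by $\tilde\cF$.
In the second term, insert a cutoff in $Q$, and replace $Z$ by a smooth
function of $Z$ which is the identity near zero and has bounded derivatives.
If the range of this function is small enough, the $Q$-derivative of the
first equation is bounded by $\Lambda+\frac12$. Since
$\|e^{(T-\mu)s}\|\leq e^{-(\mu-1)s}$, estimate \eqref{semi} holds with
$\gamma=\mu-2=4(\Lambda+1)$.

Apply Proposition \ref{p:casc} on a ball of $\R^N$ containing a neighborhood
of $B\times\{0\}$. It gives a potential, a vector field $\hat\cG$ close to
$\mathcal C$ in $C^1$, a function $\hat h$ close to $S$, numbers
$\eps,\hat\varsigma$, and profiles $\hat U_x$ with position $X$. Add to the
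modified system the difference $\hat\cG-\mathcal C$, cut off outside a
neighborhood of $B\times\{0\}$. The result coincides with $\hat\cG$ near
$B\times\{0\}$, and Proposition \ref{p:im} applies to it. We obtain an
invariant graph $Z=\psi(Q)$ which is arbitrarily small in $C^1$. The vector
field $\cG$ induced on the graph is arbitrarily close to $\cF$ in $C^1(B)$.

Let $x(Q)$ be the point $(Q,\psi(Q))$, and put
\begin{gather*}
\varsigma=\hat\varsigma\mu^k,\qquad
h(Q)=\mu^{-k}\big(\hat h(x(Q))-\ell(\cG(Q))\big),\\
R=X-\frac{\hat\varsigma}\eps\,\ell(Q),\qquad
U_Q=\TT_{\hat\varsigma\ell(Q)/\eps}\,\hat U_{x(Q)}.
\end{gather*}
By \eqref{Fhat}, $h$ is arbitrarily close to $Q_1$ on $B$. Since
$\hat\varsigma=\eps\eta$ is as small as we like, $\varsigma|h|\leq\frac12$ on
$B$. Property (i) follows from the same property of $\hat U_x$.

Let $\cO$ be as in (ii). By \eqref{phase}, $x(\cO)$ has an open neighborhood
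whose forward orbits remain where the modifications are inactive, and
converge exponentially to orbits on the graph starting in $x(\cO)$. Apply
property (ii) of Proposition \ref{p:casc} to this neighborhood. Since
$\hat h$ is Lipschitz and $\hat U_x$ is continuous in $x$, we obtain (ii).
The statement on nearby potentials is inherited from Proposition
\ref{p:casc}. \qquad\endproof

\begin{Remark}\label{r:par}\rm
Let the polynomial $F=F_\alpha$ depend affinely on a parameter $\alpha$ in a
compact square. The vectors $\pi^\nu$ can be chosen independent of $\alpha$,
and then $G_i$, $g$ and $V$ can be chosen affine in $\alpha$. In both
applications of Proposition \ref{p:im}, add $\alpha$ to the
finite-dimensional variables, with $\alpha'=0$. We obtain Theorem
\ref{t:univ} for all $\alpha$ at once, with $\cG_\alpha$ jointly $C^1$ in
$(Q,\alpha)$.
\end{Remark}

\medskip
\emph{Proof of Corollary \ref{c:ex}.} The family $(U_Q)_{Q\in B}$ is compact
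in $\cX_v$. So for the solutions in Theorem \ref{t:univ}(ii) we have
$R_\delta=R+O(1)$ as $t\to\infty$, for every $0<\delta<|v|$.

(i) Take the van der Pol equation $\ddot q=(1-q^2)\dot q-q$. Its hyperbolic
attracting limit cycle persists for $\cG$ when $\theta$ is small. Let $\cO$
be a small neighborhood of the cycle. Since no two $U_Q$ are translates,
\eqref{front} and uniqueness for the Cauchy problem show that $U_Q$ is not a
traveling wave profile when $\cG(Q)\neq0$.

(ii) Let $a_\pm(q)=(1-q^2)(2\pm q)$, and consider
\[
\ddot q=(1-5q^2)\dot q-2q(1-q^2)(4-q^2)
+\alpha_+\big(\dot q+a_-(q)\big)+\alpha_-\big(\dot q-a_+(q)\big).
\]
For $\alpha=0$, substitution shows that the curves
$\Gamma_\pm=\{\dot q=\pm a_\pm(q),\ |q|<1\}$ are orbits. They form a
heteroclinic cycle between the saddles $(\pm1,0)$, each of which has the
eigenvalues $2$ and $-6$.

Let $\Delta_\pm(\alpha)$ be the signed distance, on the line $q=0$, between
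the two separatrices near $\Gamma_\pm$. The coefficient of $\alpha_\mp$
vanishes on $\Gamma_\pm$, so $\Delta_\pm=0$ when $\alpha_\pm=0$. The
coefficient of $\alpha_\pm$ has a strict sign on $\Gamma_\pm$, so Melnikov's
formula gives $\partial\Delta_\pm/\partial\alpha_\pm\neq0$ at $\alpha=0$. On a
small square, $\Delta_\pm$ therefore has opposite strict signs on the two
sides $\alpha_\pm=\mathrm{const}$. For small $\theta$ the same is true for the
family $\cG_\alpha$ of Remark \ref{r:par}. By the Poincar\'e-Miranda theorem,
some $\cG_\alpha$ has a heteroclinic cycle close to the original one. We fix
this $\alpha$.

Near each saddle, let $r_u$ and $r_s$ be the distances to the stable and the
unstable manifold, measured along the unstable and the stable eigendirection,
respectively. If the square and $\theta$ are small, then in small
neighborhoods of the saddles
\[
r_u\leq\dot r_u\leq2.1\,r_u,\qquad\dot r_s\leq-5.9\,r_s,
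\qquad|h\mp1|\leq\tfrac1{10}.
\]
Let $\cO$ be a small open set inside the cycle and close to it. An orbit from
$\cO$ visits the two neighborhoods alternately, with transitions of bounded
duration. After a visit of duration $s_l$ it is within $Ce^{-5.9s_l}$ of the
cycle. Hence $s_{l+1}\geq\frac{5.9}{2.1}s_l-C\geq2s_l$.

At the end of the $l$th visit the elapsed time is at most $2s_l+Cl$. The
integral of $\pm h$ up to then is at least
\[
s_l-s_{l-1}-\tfrac15s_l-Cl\geq\tfrac3{10}s_l-Cl,
\]
where $\pm$ is the sign of the saddle just visited. Consequently
\[
\tfrac12\leq\liminf_{t\to\infty}\frac{R(t)}t\leq1-\frac\varsigma8,\qquad
\limsup_{t\to\infty}\frac{R(t)}t\geq1+\frac\varsigma8.
\]

(iii) Choose a smooth function $q(s)$ equal to $e^s$ near $-\infty$ and to
$e^{-s/2}\cos s$ near $+\infty$. In general position, $(q,\dot q,\ddot q)$ is
an embedded curve in $\R^3\setminus\{0\}$. Define $F=q^{(3)}$ on this curve.
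Extend $F$ smoothly so that near the origin \eqref{ode} is the linear
equation with characteristic roots $1$ and $-\frac12\pm i$. Then $\cF$ has an
orbit homoclinic to a saddle-focus whose real eigenvalue exceeds the modulus
of the real part of the complex pair. By Shilnikov's theorem
\cite{shil}, \cite[Sec.~6.5]{gh}, $\cF$ has a hyperbolic suspended horseshoe.
It persists for $\cG$ when $\theta$ is small.

The arguments for (i) and (iii) use only the closeness of $\cG$ to $\cF$ in
$C^1$, so they apply to all nearby potentials. \qquad\endproof

\medskip
\emph{Proof of Theorem \ref{t:main}.} If (a) holds, we rescale to $D=I$. Then
$\nu_0>0$ gives $c_0=0$, and Theorem \ref{t:equal}(i) implies (b) and (c).

Suppose that (a) fails. The potentials of Corollary \ref{c:ex} satisfy (H1)
and $\nu_0>0$. Every non-empty open subset of $\cX_v$ contains a smooth
function which is constant near both ends. For the open sets of Corollary
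\ref{c:ex}, the corresponding solution satisfies (H2) and $c^*\geq\frac12$.
Part (ii) of the corollary then shows that (b) fails, and part (i) shows that
(c) fails. \qquad\endproof

\end{document}
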